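\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
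\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Determining a distributional potential]{Determining a distributional potential from Cauchy data in transversally anisotropic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dos Santos Ferreira, Kenig and Salo proved that on an admissible manifold of dimension $n \geq 3$ the Cauchy data of the Schr\"odinger equation determine a potential in $L^{n/2}$. We show that the potential may be any distribution in $W^{-1,n}$, and that the transversal manifold only needs to have an injective ray transform. An example shows that neither of the exponents $n/2$ and $n$ can be lowered without a further hypothesis. If the equation satisfies a G{\aa}rding inequality, then $W^{-1,3}$ suffices in every dimension. We also recover conformal factors of class $W^{1,3}$ in every dimension. The main estimate is a gain of half a derivative for products of eigenfunctions with nearby eigenvalues.
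\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{sec_intro}

This paper asks how singular a potential on a Riemannian manifold may be if it is to be determined by boundary measurements for the Schr\"odinger equation. The question goes back to the problem of Calder\'on \cite{Cal}, in which one seeks the conductivity $\gamma$ of a body from voltages and currents on its surface. The substitution $u = \gamma^{1/2} v$ turns $\mdiv(\gamma \nabla v) = 0$ into a Schr\"odinger equation with potential $\gamma^{-1/2} \Delta \gamma^{1/2}$. A conductivity with one derivative thus produces a potential which is a distribution of order one. The same happens in the anisotropic problem, for a metric in a known conformal class.

We work in the geometries introduced in \cite{DKSU} and \cite{DKLS}.

\begin{definition}
A compact Riemannian manifold $(M,g)$ with smooth boundary and of dimension $n \geq 3$ is \emph{conformally transversally anisotropic} (CTA) if $M \subset \R \times M_0^{\mathrm{int}}$ and $g = c(e \oplus g_0)$. Here $(M_0,g_0)$ is a compact manifold with boundary, $e$ is the Euclidean metric, and $c$ is smooth and positive. It is \emph{admissible} if $(M_0,g_0)$ can be taken simple.
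\end{definition}

We say that the \emph{transversal ray transform is injective} if a compactly supported distribution in $M_0^{\mathrm{int}}$ is determined by its integrals over the non-tangential geodesics of $M_0$. Section \ref{sec_ray} gives the precise meaning. All admissible manifolds have this property.

Potentials will be complex distributions on a neighbourhood of $M$ which are supported in $M$, and $W^{-s,p}(M)$ and $H^{-s}(M)$ denote the corresponding Sobolev spaces. Thus $W^{-1,p}(M)$ is the dual of $W^{1,p'}(M)$. The equation $(-\Delta_g + q)u = 0$ is defined by the bilinear form
$$
B_{g,q}(u,v) = \int_M \ip{\dd u}{\dd v} \,\dd V + \ip{q}{uv}.
$$
The usual $H^1$ theory applies when this form is bounded and satisfies a G{\aa}rding inequality, that is, when for some $C > 0$ and all $u,v \in C^{\infty}(M)$
\begin{equation} \label{garding}
\begin{gathered}
\abs{B_{g,q}(u,v)} \leq C \norm{u}_{H^1} \norm{v}_{H^1}, \\
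\re B_{g,q}(u,\bar{u}) \geq C^{-1} \norm{u}_{H^1}^2 - C \norm{u}_{L^2}^2.
\end{gathered}
\end{equation}
This holds for every $q \in W^{-1,n}(M)$ (see Appendix \ref{app_wellposed}). A solution is a function $u \in H^1(M)$ such that $B_{g,q}(u,\,\cdot\,)$ vanishes on $H^1_0(M)$. This functional then defines $\partial_{\nu} u \in H^{-1/2}(\partial M)$, and the Cauchy data set is
$$
C_{g,q} = \{ (u|_{\partial M}, \partial_{\nu} u) \,;\, u \text{ is a solution} \}.
$$
It is the graph of the Dirichlet-to-Neumann map (DN map) when $0$ is not a Dirichlet eigenvalue. Our main result is the following.

\begin{thm} \label{thm_main}
Let $(M,g)$ be admissible, or more generally a CTA manifold whose transversal ray transform is injective. If $C_{g,q_1} = C_{g,q_2}$, then $q_1 = q_2$ in each of the following cases:
\begin{enumerate}
\item[(a)] $q_1, q_2 \in W^{-1,n}(M)$;
\item[(b)] $q_1, q_2 \in W^{-1,3}(M)$ satisfy \eqref{garding};
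\item[(c)] $q_1, q_2 \in H^{-1+\delta}(M)$ satisfy \eqref{garding} and $q_1 - q_2 \in H^{-1/2-\delta}(M)$, for some $0 \leq \delta \leq 1/4$.
\end{enumerate}
\end{thm}

Dos Santos Ferreira, Kenig and Salo \cite{DKS} proved uniqueness for $L^{n/2}$ potentials on admissible manifolds. Part (a) contains their theorem, since $L^{n/2} \subset W^{-1,n}$. It also covers, for instance, $L^{n-1}$ densities on Lipschitz hypersurfaces. The exponents in (b) and (c) do not depend on the dimension. For $\delta = 1/4$, part (c) gives uniqueness among $H^{-3/4}$ potentials satisfying \eqref{garding}. For $\delta = 0$ it asks nothing of the individual potentials except \eqref{garding}, which implies $q \in H^{-1}$.

For $0 \leq s \leq 1$ and $1 < p < \infty$, part (a) applies to all of $W^{-s,p}$ when $p \geq n/(2-s)$. The next result shows that this range cannot be enlarged. In it, Cauchy data are taken over the distributional solutions of finite energy, meaning that $u \in H^1$ and $\int \abs{q} \abs{u}^2 < \infty$.

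\begin{thm} \label{thm_example}
Let $M$ be the Euclidean unit ball in $\R^n$, $n \geq 3$. There is a real radial potential $q \neq 0$, smooth away from the origin and zero near $\partial M$, such that $\abs{q(x)} \leq \abs{x}^{-2} \log(1/\abs{x})$ and $C_{e,q}$ is a dense subspace of $C_{e,0}$.
\end{thm}

So the DN map of $q$ is densely defined, and its closure is the DN map of the zero potential. (We do not claim that the Dirichlet problem is solvable for all data. Under \eqref{garding} Cauchy data sets are closed, and there is no such distinction.) This potential lies in $L^p$ for all $p < n/2$, hence in $W^{-s,p}$ for all $p < n/(2-s)$. When $n \geq 4$ it also shows that \eqref{garding} cannot be omitted from (b).

For conformal factors no analogue of \eqref{garding} has to be assumed. We define the DN map of a metric $cg$ through its energy form $\int_M c^{(n-2)/2} \ip{\dd u}{\dd v}_g \,\dd V_g$.

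\begin{thm} \label{thm_conformal}
Let $(M,g)$ be as in Theorem \ref{thm_main}, and let $c_1, c_2 \in W^{1,3}(M)$ be bounded above and below by positive constants. If $c_1 g$ and $c_2 g$ have the same DN map, then $c_1 = c_2$.
\end{thm}

In Euclidean domains the basic uniqueness theorem is that of Sylvester and Uhlmann \cite{SU}. Distributional potentials were treated in \cite{GLU} for conormal singularities, and in \cite{HT}, \cite{Hab} for conductivities with one derivative. Haberman \cite{Hab} reached $W^{1,n}$ conductivities for $n = 3,4$. Chen, Jiang, Liu and Tao recently obtained $W^{1,n}$ in all dimensions \cite{CJLT1}, and then $W^{1,2}$ \cite{CJLT2}. In Euclidean domains, therefore, Theorem \ref{thm_conformal} is not new. On admissible and CTA manifolds the earlier papers \cite{DKSU}, \cite{DKS}, \cite{DKLS}, \cite{KU} concern potentials which are functions. For smooth coefficients the geometric hypotheses have now been removed altogether: see \cite{OAI} for metrics and \cite{CJLT3} for real potentials. The example in Theorem \ref{thm_example} is a relative of the transparent potentials of fixed energy scattering \cite{Sab}. The exponent $n/2$ is also known to be sharp for unique continuation \cite{KT}.

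The proofs use the following estimate, which takes the place of the $L^p$ Carleman estimate of \cite{DKS}. A Euclidean estimate of the same kind, for densities evolving under the Schr\"odinger flow, appears in \cite{CHP}.

\begin{thm} \label{thm_products}
Let $Y$ be a closed Riemannian manifold of dimension $m \geq 2$, and let $(\psi_j)$ be a real orthonormal basis of $L^2(Y)$ with $-\Delta \psi_j = \lambda_j^2 \psi_j$ and $\lambda_j \geq 0$. If $s \geq 1/2$ and $1 \leq \nu \leq \Lambda$, then
$$
\sum_{\substack{\lambda_j, \lambda_k \leq \Lambda \\ \abs{\lambda_j - \lambda_k} \leq \nu}} \abs{\ip{f}{\psi_j \psi_k}}^2 \leq C_s \, \nu \Lambda^{m+2s-1} \norm{f}_{H^{-s}(Y)}^2.
$$
\end{thm}

The closest work to ours is \cite{CJLT1}, and we take its main idea. One does not invert the conjugated Schr\"odinger operator. Instead one starts from a family of about $\tau^{n-2}$ harmonic functions, corrects those in a subspace of small codimension, and controls the rest by a trace inequality. In \cite{CJLT1} the codimension is $o(\tau^{n-2})$. This is enough there because an average over the direction of the linear Carleman weight gains a full derivative on the potential.

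On a CTA manifold only one direction is available in general. We average over $\tau$ alone, which by Theorem \ref{thm_products} gains half a derivative. We make up for the other half by reducing the codimension to $O(\tau^{n-3} \log \tau)$, through an estimate in the Schatten class $\Sch_3$. This is where the exponent $3$ comes from. The dyadic decomposition and the use of averaging follow \cite{HT} and \cite{Hab}. The periodic inverse of the conjugated Laplacian combines \cite{Hah} and \cite{KSU}.

\begin{remark}
The natural statement would be that \eqref{garding} alone implies uniqueness, and correspondingly that $W^{1,2}$ suffices in Theorem \ref{thm_conformal}. We do not prove this. By part (c), what is missing for potentials is that equal Cauchy data force $q_1 - q_2 \in H^{-1/2}$. Our method also does not apply to manifolds without a limiting Carleman weight.
\end{remark}

Section \ref{sec_schatten} proves Theorem \ref{thm_products} and derives Schatten class estimates from it. Complex geometrical optics solutions are constructed in Section \ref{sec_cgo}. Theorems \ref{thm_main} and \ref{thm_conformal} are proved in Section \ref{sec_recover}, up to a lemma on the ray transform which is given in Section \ref{sec_ray}. Section \ref{sec_example} contains the proof of Theorem \ref{thm_example}. Two appendices deal with wellposedness and with boundary values of conformal factors.

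\section{Schatten class estimates} \label{sec_schatten}

All pairings are bilinear. We identify a bounded bilinear form on Hilbert spaces with the corresponding operator, and $S^t$ is the transpose of $S$. For the Schatten classes $\Sch_p$, including H\"older's inequality and interpolation, see \cite{Sim}. Two facts will be used repeatedly. First, by the singular value decomposition, for each $\eta > 0$
\begin{equation} \label{split}
S = S' + S'', \qquad \norm{S'} \leq \eta, \quad \rank S'' \leq \eta^{-p} \norm{S}_{\Sch_p}^p.
\end{equation}
Second, if $S$ maps a Hilbert space $\cH$ to continuous functions or $1$-forms on a compact manifold, then
\begin{equation} \label{mult}
\norm{wS}_{\Sch_p} \lesssim \norm{w}_{L^p} \norm{S}_{\cH \to L^{\infty}}^{2/p} \norm{S}_{\cH \to L^2}^{1-2/p}, \qquad 2 \leq p \leq \infty.
\end{equation}
For $p = 2$ this holds because $\sum \abs{Se_j(x)}^2 \lesssim \norm{S}_{\cH \to L^{\infty}}^2$ for an orthonormal basis $(e_j)$. The case $p = \infty$ is trivial, and the others follow by interpolation.

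We also need two standard results on $D = \sqrt{-\Delta_Y}$. For $\abs{t}$ less than some $t_0 > 0$, the kernel of $\e^{itD}$ is, modulo a smooth function,
\begin{equation} \label{parametrix}
\int_{T_y Y} \e^{i \ip{\exp_y^{-1} x}{\xi} + it\abs{\xi}} a(t,x,y,\xi) \,\dd \xi,
\end{equation}
where $a$ is a symbol of order $0$ supported near $x = y$; see for instance \cite{CH}. Moreover (\cite{Hor}, \cite{Xu})
\begin{equation} \label{cluster}
\sum_{\lambda \leq \lambda_j < \lambda+1} \abs{\nabla^k \psi_j(x)}^2 \lesssim (1+\lambda)^{m-1+2k}, \qquad k = 0,1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_products}]
Restriction to the diagonal maps $H^{s+m/2}(Y \times Y)$ to $H^s(Y)$. By duality, the terms with $\lambda_j, \lambda_k \leq 3\nu$ contribute at most $C \nu^{m+2s} \norm{f}_{H^{-s}}^2$, which is acceptable. In any other term, $\lambda_j$ and $\lambda_k$ both lie in $[L/2, 4L]$ for some $L = 2^i \nu \leq \Lambda$ with $i \geq 1$.

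Take $0 \leq \beta \in C^{\infty}_0((0,\infty))$ equal to $1$ on $[1/2,4]$. Take a Schwartz function $\varrho \geq 0$ with $\varrho \geq 1$ on $[-1,1]$ and $\supp \hat{\varrho} \subset (-t_0/2, t_0/2)$. It is enough to show that
\begin{equation} \label{dyadic_sum}
\sum_{j,k} \varrho\Big( \frac{\lambda_j - \lambda_k}{\nu} \Big) \beta\Big( \frac{\lambda_j}{L} \Big) \beta\Big( \frac{\lambda_k}{L} \Big) \abs{\ip{f}{\psi_j \psi_k}}^2 \lesssim \nu L^{m+2s-1} \norm{f}_{H^{-s}}^2.
\end{equation}
Let $U(t,x,y)$ be the kernel of $\beta(D/L) \e^{itD}$. The left side of \eqref{dyadic_sum} is the Hermitian form in $f$ with kernel
$$
\mathcal{K}(x,y) = \frac{1}{2\pi} \int \hat{\varrho}(t) \abs{U(t/\nu,x,y)}^2 \,\dd t.
$$
We have $\beta(D/L) \e^{itD} = (2\pi)^{-1} \int L \hat{\beta}(Lr) \e^{i(t+r)D} \,\dd r$, and $\beta$ vanishes near $0$. Hence for $\abs{t} \leq t_0/2$, up to $O(L^{-\infty})$ in $C^{\infty}$, the kernel $U$ has the form \eqref{parametrix} with an amplitude $a_L(t,x,y,\xi/L)$. The functions $a_L$ are bounded in $C^{\infty}$, and are supported in a fixed annulus in the last variable.

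Use a local orthonormal frame to identify $T_y Y$ with $\R^m$, and write the two frequencies in $\abs{U}^2$ as $L\eta \pm \theta/2$. Then
$$
\abs{L\eta + \theta/2} - \abs{L\eta - \theta/2} = \frac{2 \, \eta \cdot \theta}{\abs{\eta + \theta/2L} + \abs{\eta - \theta/2L}},
$$
and the denominator is smooth and comparable to $1$ on the support of the amplitudes. Integrating in $t$ we obtain, up to $O(L^{-\infty})$,
\begin{gather*}
\mathcal{K}(x,y) = \int \e^{i \ip{\exp_y^{-1} x}{\theta}} b(x,y,\theta) \,\dd \theta, \\
b(x,y,\theta) = L^m \int G\Big( \frac{\eta \cdot \theta}{\nu}, \eta, \frac{\theta}{L}, x, y \Big) \,\dd \eta.
\end{gather*}
Here $G$ is Schwartz in its first variable, and smooth and compactly supported in the others, uniformly in $L$ and $\nu$. In particular $\abs{\theta} \lesssim L$ on the support of $b$. We claim that
$$
\abs{\partial_{\theta}^{\alpha} \partial_{x,y}^{\alpha'} b} \lesssim \nu L^m (\nu + \abs{\theta})^{-1-\abs{\alpha}}.
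$$
This is clear for $\abs{\theta} \leq \nu$. If $\abs{\theta} \geq \nu$ we may assume $\abs{\theta_1} \gtrsim \abs{\theta}$, and taking $r = \eta \cdot \theta/\nu$ as a variable in place of $\eta_1$ gives
$$
b = \frac{\nu L^m}{\abs{\theta_1}} \iint G\Big( r, \Big( \frac{\nu r - \eta' \cdot \theta'}{\theta_1}, \eta' \Big), \frac{\theta}{L}, x, y \Big) \,\dd r \,\dd \eta'.
$$
Each derivative in $\theta$ now gains a factor $\abs{\theta}^{-1}$, which proves the claim.

Since $s \geq 1/2$ and $\abs{\theta} \lesssim L$, the amplitudes $b/(\nu L^{m+2s-1})$ are bounded in the symbol class $S^{-2s}$. So $\mathcal{K}/(\nu L^{m+2s-1})$ is a bounded family of pseudodifferential operators of order $-2s$, and \eqref{dyadic_sum} follows.
\end{proof}

From now on $m = n-1$ and $X = (\R/2\pi\Z) \times Y$, with the product metric. Let $T$ be large, let $\tau \in [T,2T]$, and write $\Av$ for the mean over $\tau$ in this interval. Put $z = \tau + i/2$ and
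$$
P_z = -\Delta_X + 2z \partial_{x_1} - z^2.
$$
Locally $P_z = \e^{zx_1} (-\Delta_X) \e^{-zx_1}$, and $P_z^t = P_{-z}$. The function $\e^{ilx_1} \psi_j$, $l \in \Z$, is an eigenfunction of $P_{\pm z}$ with eigenvalue
\begin{equation} \label{symbol}
\big( \lambda_j - \tau + i(\pm l - \tfrac{1}{2}) \big) \big( \lambda_j + \tau - i(\pm l - \tfrac{1}{2}) \big).
\end{equation}
Thus $P_{\pm z}^{-1}$ is uniformly bounded on each $H^k(X)$.

Let $C_0 \geq 4$ be a constant, to be fixed in Section \ref{sec_cgo}. Let $\Pi$ be the projection on the modes with $\abs{l}, \lambda_j \leq C_0 T$. For $\mu = 1, 2, 4, \ldots$ let $\Pi_{\mu}$ be the projection on those of these modes for which
$$
\mu \leq 1 + \abs{l} + \abs{\lambda_j - \tau} < 2\mu.
$$
Only $\mu \lesssim T$ occurs. These projections commute with complex conjugation. Define
$$
E = \sum_{\mu} (T\mu)^{-1/2} \Pi_{\mu}.
$$
By \eqref{symbol}, $E P_{\pm z} E$ and its inverse are uniformly bounded on $\Pi L^2(X)$. By \eqref{cluster}, for $k = 0,1$,
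\begin{equation} \label{pi_bounds}
\norm{\nabla^k \Pi_{\mu}}_{L^2 \to L^2} \lesssim T^k, \qquad \norm{\nabla^k \Pi_{\mu}}_{L^2 \to L^{\infty}} \lesssim \mu T^{k+\frac{n-2}{2}}.
\end{equation}
Applying \eqref{mult} and summing a geometric series in $\mu$, we get
\begin{equation} \label{wE}
\norm{w \, T^{-k} \nabla^k E}_{\Sch_p}^p \lesssim T^{n-p} \norm{w}_{L^p}^p, \qquad p = 2,3, \quad k = 0,1.
\end{equation}

Given $q \in H^{-1}(X)$, write $q = q_{\leq T} + q_{>T}$ according to the spectrum of $\sqrt{-\Delta_X}$, and set
$$
\eps_q(T)^2 = T^{-1} \norm{q_{\leq T}}_{H^{-1/2}}^2 + T^2 \norm{q_{>T}}_{H^{-2}}^2.
$$
Expanding $q$ in eigenfunctions shows that
\begin{equation} \label{eps_sum}
\sum_{k \geq 0} \eps_q(2^k)^2 \lesssim \norm{q}_{H^{-1}}^2,
\end{equation}
and that $\eps_q(T) = o(T^{-\delta})$ if $q \in H^{-1+\delta}$ with $0 \leq \delta < 1/2$.

\begin{prop} \label{prop_schatten}
For $s \geq 1/2$ one has
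\begin{equation} \label{block}
\Av \norm{\Pi_{\nu} q \Pi_{\mu}}_{\Sch_2}^2 \lesssim \mu \nu \min(\mu,\nu) \, T^{n+2s-3} \norm{q}_{H^{-s}(X)}^2.
\end{equation}
The same holds with $T^{n+2s-3} \norm{q}_{H^{-s}}^2$ replaced by $T^{n-1} \eps_q(T)^2$. Further,
\begin{align}
\Av \norm{EqE}_{\Sch_2}^2 &\lesssim T^{n-2} \eps_q(T)^2, \label{EqE2} \\
\Av \norm{EqE}_{\Sch_3}^3 &\lesssim T^{n-3} (\log T) \norm{q}_{W^{-1,3}(X)}^3. \label{EqE3}
\end{align}
\end{prop}

\begin{proof}
By symmetry let $\mu \leq \nu$, and write $q = \sum q_l(x') \e^{ilx_1}$. The range of $\Pi_{\mu}$ contains $O(\mu)$ frequencies in $x_1$, and a given $\psi_j$ occurs in it only for $\tau$ in an interval of length $4\mu$. Therefore
$$
\Av \norm{\Pi_{\nu} q \Pi_{\mu}}_{\Sch_2}^2 \lesssim \frac{\mu^2}{T} \sum_{\abs{l} \leq 4\nu} \ \sum_{\substack{\lambda_j, \lambda_k \leq C_0 T \\ \abs{\lambda_j - \lambda_k} \leq 4\nu}} \abs{\ip{q_l}{\psi_j \psi_k}}^2.
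$$
Split $q_l = q_l' + q_l''$, where $q_l'$ contains the frequencies $\lambda_i \geq \abs{l}$. We apply Theorem \ref{thm_products} to $q_l'$, noting that $\norm{q_l'}_{H^{-s}(Y)} \lesssim \norm{q_l \e^{ilx_1}}_{H^{-s}(X)}$. For $q_l''$, Bessel's inequality and \eqref{cluster} bound the inner sum by a constant times
$$
T^m \norm{q_l''}_{L^2}^2 \lesssim T^m \nu^{2s} \norm{q_l \e^{ilx_1}}_{H^{-s}(X)}^2.
$$
Since $\nu^{2s} \lesssim \nu T^{2s-1}$, this proves \eqref{block}. The version with $\eps_q$ follows by taking $s = 1/2$ for $q_{\leq T}$ and $s = 2$ for $q_{>T}$.

Let $S_{\nu\mu} = \Pi_{\nu} EqE \Pi_{\mu}$ with $\mu \leq \nu$. We have shown that $\Av \norm{S_{\nu\mu}}_{\Sch_2}^2 \lesssim \mu T^{n-3} \eps_q(T)^2$, and summation gives \eqref{EqE2}. Now write $q = f + \mdiv F$. From \eqref{block} with $s = 1$ and from \eqref{pi_bounds},
$$
\Av \norm{S_{\nu\mu}}_{\Sch_2}^2 \lesssim \mu T^{n-3} \norm{(f,F)}_{L^2}^2, \qquad \norm{S_{\nu\mu}} \lesssim (\mu\nu)^{-1/2} \norm{(f,F)}_{L^{\infty}}.
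$$
Interpolating the linear map $(f,F) \mapsto S_{\nu\mu}$, with values in $L^p(\dd\tau/T; \Sch_p)$, yields
$$
\Av \norm{S_{\nu\mu}}_{\Sch_3}^3 \lesssim (\mu/\nu)^{1/2} \, T^{n-3} \norm{(f,F)}_{L^3}^3.
$$
For fixed $r$, the $O(\log T)$ blocks with $\nu = 2^r \mu$ have mutually orthogonal initial spaces and mutually orthogonal ranges. The cubes of their $\Sch_3$ norms therefore add. The triangle inequality in $r \in \Z$ then gives \eqref{EqE3}.
\end{proof}

\section{Complex geometrical optics} \label{sec_cgo}

In this section $g = e \oplus g_0$ and $M \subset (-1,1) \times K^{\mathrm{int}}$, where $K \subset M_0^{\mathrm{int}}$ is compact. We embed $M_0$ in a closed manifold $Y$ of the same dimension, so that $M \subset X$.

We begin with harmonic functions. Let $\phi_t$ be the unit speed geodesic flow on $T^* Y \setminus 0$. Let $a \in C^{\infty}_0(T^* Y)$ be supported in $\{ 5/4 < \abs{\xi} < 7/4 \}$, and let $\chi \in C^{\infty}_0(\R)$ be real. We call the pair $(a,\chi)$ \emph{adapted} if $\phi_t(\supp a)$ lies over $Y \setminus K$ for all $t \in \supp \chi'$. For $\alpha \in \R$ put
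\begin{equation} \label{Psi}
\Psi_{\alpha}(x') = \int_{T^*_{x'} Y} \int_{\R} \chi(t)^2 \e^{i\alpha t} \abs{a(\phi_{-t}(x',\xi))}^2 \,\dd t \,\dd \xi.
\end{equation}

\begin{prop} \label{prop_free}
Fix an adapted pair and $\alpha \in \R$. There are operators $J_{\pm}: L^2(Y) \to C^{\infty}(X)$, depending on $T$ and continuously on $\tau$, such that:
\begin{enumerate}
\item[(i)] $P_{\pm z} J_{\pm} c = 0$ near $M$ for all $c \in L^2(Y)$;
\item[(ii)] $\norm{\Pi_{\mu} J_{\pm}} \lesssim \mu^{-3}$ and $\norm{(1-\Pi) J_{\pm}}_{L^2 \to C^1} = O(T^{-\infty})$;
\item[(iii)] as $T \to \infty$ one has, in $C^1$ near $M$,
$$
T^{2-n} \Av \sum_j (J_+ \psi_j)(J_- \psi_j) \to (2\pi)^{2-n} \e^{-\alpha x_1} \Psi_{\alpha}(x').
$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Op(a)$ be a semiclassical quantization of $a$ with parameter $1/T$; see \cite{Zw} for the calculus. For real $\omega$ set
$$
W(\omega) = \int \chi(t) \e^{it(\omega - D)} \Op(a) \,\dd t = \hat{\chi}(D - \omega) \Op(a).
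$$
An integration by parts gives
$$
(D^2 - \omega^2) W(\omega) = -i \int \chi'(t) \e^{it(\omega - D)} (D + \omega) \Op(a) \,\dd t.
$$
The pair is adapted, so by Egorov's theorem this is $O(T^{-\infty})$ from $L^2(Y)$ to every $C^k(K)$ when $\abs{\omega} \lesssim T$. Take $\vartheta \in C^{\infty}_0((-\pi,\pi))$ equal to $1$ on $[-1,1]$, and put
$$
J_+^0 c = \vartheta(x_1) \e^{(i/2 - \alpha)x_1} W(\tau + \alpha) c, \qquad J_-^0 c = \vartheta(x_1) \e^{-ix_1/2} \, \overline{W(\tau) \bar{c}}.
$$
Then $P_{\pm z} J_{\pm}^0 = O(T^{-\infty})$ on $[-1,1] \times K$. Let $\zeta$ be a smooth cutoff supported in this set and equal to $1$ near $M$. The operators
$$
J_{\pm} = J_{\pm}^0 - P_{\pm z}^{-1} \zeta P_{\pm z} J_{\pm}^0
$$
satisfy (i), and $J_{\pm} - J_{\pm}^0 = O(T^{-\infty})$ from $L^2(Y)$ to every $C^k(X)$. Property (ii) follows from the rapid decay of $\hat{\chi}$ and of the Fourier coefficients in $x_1$.

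Near $M$, and up to $O(T^{-\infty})$, the sum in (iii) is $\e^{-\alpha x_1}$ times the kernel of $W(\tau+\alpha) W(\tau)^*$ on the diagonal. The support of $a$ makes $W(\omega)$ smoothing, with norms $O((T+\abs{\omega})^{-\infty})$, when $\omega \notin [9T/8, 15T/8]$. We may thus integrate over all real $\tau$, and
$$
\int_{\R} W(\tau+\alpha) W(\tau)^* \,\dd \tau = 2\pi \int \chi(t)^2 \e^{i\alpha t} \e^{-itD} \Op(a) \Op(a)^* \e^{itD} \,\dd t.
$$
By Egorov's theorem this is a semiclassical pseudodifferential operator with compact microsupport. Its kernel on the diagonal is $2\pi (T/2\pi)^{n-1} (\Psi_{\alpha} + O(1/T))$ in $C^{\infty}(Y)$. Dividing by $T$ gives (iii).
\end{proof}

We record three consequences. By (ii), \eqref{pi_bounds} and \eqref{mult},
\begin{equation} \label{wJ}
\norm{w \, T^{-k} \nabla^k J_{\pm}}_{\Sch_p}^p \lesssim T^{n-2} \norm{w}_{L^p}^p, \qquad p = 2,3, \quad k = 0,1.
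\end{equation}
If $q \in H^{-1}(X)$ is fixed, we decompose $J_{\pm} = \sum \Pi_{\mu} J_{\pm} + (1-\Pi) J_{\pm}$ and use Proposition \ref{prop_schatten}. Each of the $O(\log T)$ values of $\nu$ contributes $O(T^{n-2} \eps_q(T)^2)$ to the first of the following bounds:
\begin{align}
\Av \norm{E q J_{\pm}}_{\Sch_2}^2 &\lesssim T^{n-2} \eps_q(T)^2 \log T + O(T^{-\infty}), \label{EqJ} \\
\Av \norm{J_-^t q J_+}_{\Sch_2}^2 &\lesssim T^{n-1} \eps_q(T)^2 + O(T^{-\infty}). \label{JqJ}
\end{align}
If $q \in H^{-1/2-\delta}$ with $0 \leq \delta \leq 1/4$, then \eqref{block} bounds the left side of \eqref{JqJ} by $C T^{n-2+2\delta}$.

We now add the coefficients. Potentials and conformal factors will be handled together, as the following two cases.
\begin{enumerate}
\item[(P)] $q$ satisfies \eqref{garding}, and lies in $W^{-1,3}(M)$ or in $H^{-1+\delta}(M)$ with $0 \leq \delta \leq 1/4$. We write $q = f + \mdiv F$ on $X$, with $f, F$ in $L^3$ or in $L^2$ respectively, and we put $\rho = 1$, $A = 0$.
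\item[(C)] $\rho \in W^{1,3}(X)$ is bounded above and below by positive constants. We put $A = \dd \log \rho$, $f = 0$, $F = A$, and $q = \mdiv A \in W^{-1,3}(X)$.
\end{enumerate}
Let $\cV = \rho H^1(X)$, which contains $C^{\infty}(X)$. For $v \in \cV$ write
$$
\dd_A v = \rho \,\dd(v/\rho) = \dd v - Av, \qquad \norm{v}_T^2 = \norm{\dd_A v}_{L^2}^2 + T^2 \norm{v}_{L^2}^2.
$$
The conjugated operator is given on $\cV$ by the form
$$
\fa_z(u,v) = \int_X \ip{\dd_A u - zu \,\dd x_1}{\dd_A v + zv \,\dd x_1} \,\dd V
$$
in case (C), and by this integral plus $\ip{q}{uv}$ in case (P). Thus $\fa_z(u,v) = \fa_{-z}(v,u)$. If $\varphi$ is smooth and $v \in \cV \subset W^{1,1}(X)$, an integration by parts shows that
\begin{equation} \label{form_split}
\begin{gathered}
\fa_z(\varphi,v) = \int_X (P_z \varphi) v \,\dd V + \fq(\varphi,v), \\
\fq(\varphi,v) = \int_X \big( f \varphi v - \ip{F}{v \,\dd\varphi + \varphi \,\dd_A v} \big) \,\dd V.
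\end{gathered}
\end{equation}
If $v$ is also smooth, then $\fq(\varphi,v) = \ip{Q}{\varphi v}$, where
$$
Q = q + \abs{A}^2
$$
is the full potential. We note that
\begin{equation} \label{q_bound}
\abs{\fq(\varphi,v)} \leq \big( \norm{F\varphi}_{L^2} + T^{-1} \norm{\ip{F}{\dd\varphi}}_{L^2} + T^{-1} \norm{f\varphi}_{L^2} \big) \norm{v}_T.
\end{equation}
The form $\fq$ is unchanged if $(f,F)$ is replaced by
\begin{equation} \label{regauge}
(f + \mdiv G + \ip{G}{A}, \ F - G), \qquad G \text{ a smooth $1$-form}.
\end{equation}

\begin{prop} \label{prop_cgo}
For $T$ large there are bounded operators $R_{\pm}: L^2(Y) \to \cV$, and closed subspaces $\cH_{\pm} \subset L^2(Y)$ of codimension at most $N$, such that
\begin{equation} \label{remainder_eq}
\fa_{\pm z}(R_{\pm} c, v) = -\fq(J_{\pm} c, v), \qquad c \in \cH_{\pm}, \ v \in \cV.
\end{equation}
The form $(c,c') \mapsto \fq(J_{\mp} c', R_{\pm} c)$ is the sum of a form of rank at most $N$ and a form of trace norm at most $\sigma$. Here $N$ and $\sigma$ are measurable functions of $\tau$, and
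\begin{gather*}
\Av \sigma \lesssim T^{n-2} \big( \eps_q(T)^2 \log T + o(1) \big), \\
\Av N = \begin{cases} O(T^{n-3} \log T) & \text{if } q \in W^{-1,3}, \\ o(T^{n-2-2\delta}) & \text{in case \textup{(P)} with } q \in H^{-1+\delta}. \end{cases}
\end{gather*}
\end{prop}

\begin{proof}
We first treat the high frequencies. Let $\cV_0 = (1-\Pi)\cV$, a closed subspace of $\cV$ with the norm $\norm{\,\cdot\,}_T$. If $v = \rho w \in \cV_0$, then
$$
\norm{w}_{L^2}^2 \lesssim \int v \bar{w} = \int v \, \overline{(1-\Pi)w} \lesssim (C_0 T)^{-1} \norm{w}_{L^2} \norm{\dd w}_{L^2}.
$$
So $\norm{v}_{L^2} \lesssim (C_0 T)^{-1} \norm{\dd_A v}_{L^2}$. We also have
$$
\re \fa_{\pm z}(v,\bar{v}) \geq C^{-1} \norm{\dd_A v}_{L^2}^2 - C T^2 \norm{v}_{L^2}^2,
$$
where \eqref{garding} is used in case (P). The constants in these inequalities do not depend on $C_0$. We fix $C_0$ so large that $\fa_{\pm z}$ is coercive on $\cV_0$, uniformly in $T$ and $\tau$.

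Identify $\mathcal{X} = \Pi L^2(X) \oplus \cV_0$ with $\cV$ by the bijection $\iota(y,v) = Ey + v$. Since $P_{\pm z}$ commutes with $\Pi$, \eqref{form_split} shows that $\fa_{\pm z}$ becomes an operator $\mathsf{D} + \mathsf{K}: \mathcal{X} \to \mathcal{X}'$ with
$$
\mathsf{D} = \begin{pmatrix} E P_{\pm z} E & 0 \\ 0 & \fa_{\pm z}|_{\cV_0} \end{pmatrix}, \qquad \mathsf{K} = \begin{pmatrix} EqE + (AE)^t AE & \mathsf{L}^t \\ \mathsf{L} & 0 \end{pmatrix},
$$
where $\mathsf{L} y = \fq(Ey,\,\cdot\,)|_{\cV_0}$. The inverse of $\mathsf{D}$ is uniformly bounded. We claim that
\begin{equation} \label{K_split}
\mathsf{K} = \mathsf{K}' + \mathsf{K}'', \qquad \norm{\mathsf{D}^{-1} \mathsf{K}'} \leq 1/2, \quad \rank \mathsf{K}'' \lesssim N_0,
\end{equation}
for a function $N_0$ whose mean obeys the bound stated for $N$.

Suppose first that $q \in W^{-1,3}$. Then $\norm{\mathsf{L}}_{\Sch_3}^3 \lesssim T^{n-3}$ by \eqref{q_bound} and \eqref{wE}. By \eqref{wE} and \eqref{split} we can also write
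\begin{equation} \label{AE_split}
AE = E' + E'', \qquad \norm{E'} \leq (\log T)^{-1/3}, \quad \rank E'' \lesssim T^{n-3} \log T.
\end{equation}
Applying \eqref{split} to $\mathsf{L}$ and to $EqE$ with a small fixed $\eta$, we get \eqref{K_split} with
$$
N_0 = T^{n-3} \log T + \norm{EqE}_{\Sch_3}^3.
$$
Its mean is $O(T^{n-3} \log T)$ by \eqref{EqE3}.

In case (P) with $q \in H^{-1+\delta}$ we have $A = 0$, and we take $E' = E'' = 0$ and $N_0 = \norm{\mathsf{K}}_{\Sch_2}^2$. Use \eqref{q_bound} with the representation $f = T^2 (T^2 - \Delta)^{-1} q$, $F = -\dd (T^2 - \Delta)^{-1} q$. Together with \eqref{wE} this gives
$$
\norm{\mathsf{L}}_{\Sch_2}^2 \lesssim T^{n-2} \norm{(T^2 - \Delta)^{-1/2} q}_{L^2}^2 = o(T^{n-2-2\delta}).
$$
The mean of $\norm{EqE}_{\Sch_2}^2$ has the same bound by \eqref{EqE2}. This proves the claim.

Next consider the sources $\mathsf{S}_{\pm} c = \fq(J_{\pm} c, \iota \,\cdot\,) \in \mathcal{X}'$. The first component of $\mathsf{S}_{\pm}$ is $EqJ_{\pm} + (AE)^t A J_{\pm}$. By \eqref{q_bound}, \eqref{regauge} and \eqref{wJ}, the second has Hilbert--Schmidt norm
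$$
\lesssim T^{\frac{n-2}{2}} \big( \norm{F - G}_{L^2} + C_G T^{-1} \big)
$$
for every smooth $G$, hence $o(T^{(n-2)/2})$ uniformly in $\tau$. The term $(E')^t A J_{\pm}$ is also $o(T^{(n-2)/2})$ in $\Sch_2$, by \eqref{AE_split} and \eqref{wJ}. Setting aside $(E'')^t A J_{\pm}$, we obtain
$$
\mathsf{S}_{\pm} = \mathsf{S}_{\pm}' + \mathsf{S}_{\pm}'', \quad \norm{\mathsf{S}_{\pm}'}_{\Sch_2}^2 \lesssim \norm{EqJ_{\pm}}_{\Sch_2}^2 + o(T^{n-2}), \quad \rank \mathsf{S}_{\pm}'' \lesssim N_0.
$$

With $\mathsf{D}$ taken for the corresponding sign, define
$$
\mathsf{R}_{\pm} = -(\mathsf{D} + \mathsf{K}')^{-1} \mathsf{S}_{\pm}', \quad R_{\pm} = \iota \mathsf{R}_{\pm}, \quad \cH_{\pm} = \ker \mathsf{S}_{\pm}'' \cap \ker (\mathsf{K}'' \mathsf{R}_{\pm}).
$$
On $\cH_{\pm}$ we have $(\mathsf{D} + \mathsf{K}) \mathsf{R}_{\pm} = -\mathsf{S}_{\pm}$, which is \eqref{remainder_eq}. Finally,
$$
\fq(J_{\mp} c', R_{\pm} c) = \ip{\mathsf{S}_{\mp}'' c'}{\mathsf{R}_{\pm} c} + \ip{\mathsf{S}_{\mp}' c'}{\mathsf{R}_{\pm} c}.
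$$
The first form has rank $O(N_0)$. The second has trace norm $O(\norm{\mathsf{S}_+'}_{\Sch_2} \norm{\mathsf{S}_-'}_{\Sch_2})$. We may take $N = C N_0$ and $\sigma = C \sum_{\pm} \norm{EqJ_{\pm}}_{\Sch_2}^2 + o(T^{n-2})$, and \eqref{EqJ} finishes the proof.
\end{proof}

\section{Recovering the potential} \label{sec_recover}

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_conformal}]
By Appendix \ref{app_wellposed}, part (a) of Theorem \ref{thm_main} is a special case of (b), and we may assume that $M$ and $g$ are as in Section \ref{sec_cgo}. For Theorem \ref{thm_main} we then have two operators of type (P).

For Theorem \ref{thm_conformal}, the smooth conformal factor is absorbed into $c_1$ and $c_2$. Put $\rho_j = c_j^{(n-2)/4}$. These functions have the same trace by Lemma \ref{lemma_boundary}. They therefore have extensions to $X$, as in case (C), which agree outside $M$. The energy form of $c_j g$ at $(v,w)$ is $\int_M \ip{\dd_{A_j}(\rho_j v)}{\dd_{A_j}(\rho_j w)} \,\dd V$.

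In both cases we index the objects of Section \ref{sec_cgo} by $j = 1,2$, and use a common constant $C_0$. The difference $Q = Q_1 - Q_2$ is supported in $M$. We will show that $Q = 0$.

Fix an adapted pair and $\alpha \in \R$. Let $R_+, \cH_+$ be given by Proposition \ref{prop_cgo} for the first operator, and $R_-, \cH_-$ for the second. Let $N$ and $\sigma$ be the sums of the bounds for the two operators. For $c \in \cH_+$ and $c' \in \cH_-$ write
$$
h_1 = J_+ c, \quad h_2 = J_- c', \quad r_1 = R_+ c, \quad r_2 = R_- c', \quad u_j = h_j + r_j.
$$
By \eqref{form_split} and \eqref{remainder_eq},
\begin{equation} \label{u_eq}
\fa_{1,z}(u_1,v) = \int (P_z h_1) v, \qquad \fa_{2,-z}(u_2,v) = \int (P_{-z} h_2) v,
\end{equation}
for $v$ in $\cV_1$ and $\cV_2$ respectively. The functions $P_z h_1$ and $P_{-z} h_2$ vanish near $M$. In particular $\e^{-zx_1} u_1/\rho_1$ solves the first equation in $M$.

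By hypothesis there is a solution $w$ of the second equation in $M$ with the same Cauchy data. Let $\tilde{u} = \e^{zx_1} \rho_2 w$ in $M$ and $\tilde{u} = u_1$ outside $M$. Equality of the Dirichlet data gives $\tilde{u} \in \cV_2$. Equality of the Neumann data gives $\fa_{2,z}(\tilde{u}, \rho_2 v) = \fa_{1,z}(u_1, \rho_1 v)$ for $v \in H^1(X)$. Hence, by \eqref{u_eq},
$$
\int (P_z h_1) u_2 = \fa_{2,z}(\tilde{u}, u_2) = \int (P_{-z} h_2) \tilde{u} = \int (P_{-z} h_2) u_1.
$$
Since $P_z^t = P_{-z}$, this says that $\int (P_z h_1) r_2 = \int (P_{-z} h_2) r_1$. Testing \eqref{remainder_eq} for $r_1$ against $h_2$ gives
$$
\int (P_{-z} h_2) r_1 + \fq_1(h_2, r_1) = -\ip{Q_1}{h_1 h_2},
$$
and there is a symmetric formula for $r_2$. Subtracting, we arrive at
\begin{equation} \label{identity}
\ip{Q}{(J_+ c)(J_- c')} = \fq_2(J_+ c, R_- c') - \fq_1(J_- c', R_+ c)
\end{equation}
for $c \in \cH_+$ and $c' \in \cH_-$.

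Let $\mathsf{B} = J_-^t Q J_+$. By \eqref{wJ} this is a sum of products of Hilbert--Schmidt operators on $L^2(Y)$, and
\begin{equation} \label{trace}
\tr \mathsf{B} = \Big\langle Q, \sum_j (J_+ \psi_j)(J_- \psi_j) \Big\rangle.
\end{equation}
A form which vanishes on $\cH_+ \times \cH_-$ has rank at most the sum of the two codimensions. Thus \eqref{identity} and Proposition \ref{prop_cgo} show that $\mathsf{B} = \mathsf{B}' + \mathsf{B}''$ with $\norm{\mathsf{B}'}_{\Sch_1} \leq \sigma$ and $\rank \mathsf{B}'' \lesssim N$. Let $\mathsf{P}$ be the orthogonal projection on $(\ker \mathsf{B}'')^{\perp}$. Then $\tr \mathsf{B} = \tr \mathsf{B}'(1-\mathsf{P}) + \tr \mathsf{B}\mathsf{P}$, and $\mathsf{P}$ has rank $O(N)$. By \eqref{wJ}, the operators $(A_j J_-)^t A_j J_+$ have $\Sch_{3/2}$ norm $O(T^{2(n-2)/3})$. H\"older's inequality now gives
$$
\abs{\tr \mathsf{B}} \lesssim \sigma + N^{1/2} \norm{J_-^t (q_1 - q_2) J_+}_{\Sch_2} + N^{1/3} T^{2(n-2)/3}.
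$$

Take the mean over $\tau$, and put $\eps = \eps_{q_1} + \eps_{q_2}$. The last term has mean $o(T^{n-2})$, because $\Av N = o(T^{n-2})$. For the middle term we use the Cauchy--Schwarz inequality. If $q_1, q_2 \in W^{-1,3}$, then by \eqref{JqJ} its mean is
$$
\lesssim (T^{n-3} \log T)^{1/2} \big( T^{n-1} \eps(T)^2 \big)^{1/2} + o(1) = T^{n-2} \eps(T) \sqrt{\log T} + o(1).
$$
In case (c), by the bound stated after \eqref{JqJ}, its mean is
$$
o\big( T^{(n-2-2\delta)/2} \big) \, O\big( T^{(n-2+2\delta)/2} \big) = o(T^{n-2}).
$$
In all cases, therefore,
$$
T^{2-n} \Av \abs{\tr \mathsf{B}} \lesssim \eps(T)^2 \log T + \eps(T) \sqrt{\log T} + o(1).
$$
By \eqref{eps_sum} we have $\liminf_{k \to \infty} k \, \eps(2^k)^2 = 0$, so the right side tends to $0$ along a sequence of values of $T$. The distribution $Q$ has order at most one. From \eqref{trace} and Proposition \ref{prop_free}(iii) we conclude that
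\begin{equation} \label{limit}
\ip{Q}{\e^{-\alpha x_1} \Psi_{\alpha}} = 0
\end{equation}
for all $\alpha \in \R$ and all adapted pairs. Lemma \ref{lemma_ray} below gives $Q = 0$, and this proves Theorem \ref{thm_main}.

In case (C), the equation $Q = 0$ reads
$$
\int_X \big( (\abs{A_1}^2 - \abs{A_2}^2) \varphi - \ip{A_1 - A_2}{\dd\varphi} \big) \,\dd V = 0,
$$
and by density it holds for all $\varphi \in W^{1,3}(X)$. Take $\varphi = \rho_1 \rho_2 \log(\rho_1/\rho_2)$. The result is $\int \rho_1 \rho_2 \abs{A_1 - A_2}^2 \,\dd V = 0$. So $\rho_1/\rho_2$ is locally constant on $X$. It equals $1$ outside $M$, hence everywhere, and Theorem \ref{thm_conformal} follows.
\end{proof}

\section{Ray transform} \label{sec_ray}

A unit speed geodesic $\gamma: [0,L] \to M_0$ is \emph{non-tangential} if it meets $\partial M_0$ exactly at its endpoints, and does so transversally. The initial vectors of these geodesics form an open subset $\cG$ of $\partial(SM_0)$. For $h \in C^{\infty}_0(\cG)$ let $h^{\sharp}$ be the function on $SM_0$ which is constant along non-tangential geodesics, equals $h$ at their initial vectors, and is zero elsewhere. The function
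$$
I^* h(x') = \int_{S_{x'} M_0} h^{\sharp}(x',\xi) \,\dd \xi
$$
is smooth in $M_0^{\mathrm{int}}$. The ray transform of $f \in \mathcal{E}'(M_0^{\mathrm{int}})$ is the distribution on $\cG$ given by $\ip{If}{h} = \ip{f}{I^* h}$. Our hypothesis is that $If = 0$ implies $f = 0$.

This is true when $M_0$ is simple. In that case $I\varphi \in C^{\infty}_0(\cG)$ for $\varphi \in C^{\infty}_0(M_0^{\mathrm{int}})$, so $If = 0$ gives $I^* I f = 0$. The operator $I^* I$ is an elliptic pseudodifferential operator in $M_0^{\mathrm{int}}$, so $f$ is smooth, and $I$ is injective on smooth functions. See \cite[Section 5]{DKS} for these two facts and for this argument.

\begin{lemma} \label{lemma_ray}
Assume that the transversal ray transform is injective. If a distribution $Q$ supported in $M$ satisfies \eqref{limit} for all $\alpha \in \R$ and all adapted pairs, then $Q = 0$.
\end{lemma}

\begin{proof}
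We first show that on $K$ every $I^* h$ is a linear combination of functions $\Psi_0$. Vectors and covectors are identified by the metric. By a partition of unity and polarization we may assume that $h = h_0^2$, with $h_0$ real and supported in a small neighbourhood $\mathcal{U}$ of some $v_0 \in \cG$. Let $L$ be the length of the geodesic issued from $v_0$. If $\eta > 0$ and then $\mathcal{U}$ are small, the geodesics of $Y$ issued from $\mathcal{U}$ first leave $M_0$ at a time in $(L-\eta, L+\eta)$, and they avoid $K$ at times within $3\eta$ of $0$ or of $L$.

The map $(r,v,\ell) \mapsto \ell \phi_r(v)$, for $\abs{r} < \eta$, $v \in \mathcal{U}$ and $5/4 < \ell < 7/4$, is a system of coordinates in $T^* Y$. Let $a = h_0(v) b(r,\ell)$ with $b \neq 0$ smooth and compactly supported in these ranges. Let $\chi \in C^{\infty}_0((-\eta, L+\eta))$ equal $1$ on $[0,L]$. This pair is adapted, and $\chi(t) = 1$ whenever the integrand in \eqref{Psi} is nonzero at a point over $K$. Hence on $K$ the function $\Psi_0$ is a positive multiple of $I^* h$.

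We finish by differentiating in the attenuation, as in \cite{DKLS}. Let $Q^{(k)} = \int x_1^k Q \,\dd x_1$, a distribution supported in $K^{\mathrm{int}}$. Suppose that $Q^{(i)} = 0$ for $i < k$. The $k$th derivative of \eqref{limit} at $\alpha = 0$ then gives $\ip{Q^{(k)}}{\Psi_0} = 0$ for all adapted pairs. Thus $IQ^{(k)} = 0$, and $Q^{(k)} = 0$. By induction all these moments vanish. Since $Q$ has compact support, $Q = 0$.
\end{proof}

\section{A transparent potential} \label{sec_example}

Let $t = -\log \abs{x}$ and $q(x) = \abs{x}^{-2} V(t)$. If $S$ is a spherical harmonic of degree $j$, then $u = \abs{x}^{-(n-2)/2} y(t) S(x/\abs{x})$ solves $(-\Delta + q)u = 0$ away from the origin exactly when
\begin{equation} \label{ode}
y'' = (\kappa_j^2 + V) y, \qquad \kappa_j = j + \frac{n-2}{2}.
\end{equation}
Harmonic polynomials correspond to $V = 0$ and $y = \e^{-\kappa_j t}$. We will build $V$ from widely separated blocks. The $k$th block turns the growing solution for $j = k$ into a decaying one, and keeps the solutions for $j < k$ decaying.

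For real $V \in L^1(\R)$ let $f_j$ be the Jost solution of \eqref{ode}, defined by
$$
f_j(t) = \e^{-\kappa_j t} + \int_t^{\infty} \frac{\sinh \kappa_j (r-t)}{\kappa_j} V(r) f_j(r) \,\dd r.
$$
The bounded function $\e^{\kappa_j t} f_j$ depends analytically on $V \in L^1$. If $V$ has compact support, then to the left of the support $f_j = a_j \e^{-\kappa_j t} + b_j \e^{\kappa_j t}$, where
\begin{equation} \label{ab}
a_j = 1 + \frac{1}{2\kappa_j} \int \e^{\kappa_j t} V f_j \,\dd t, \qquad b_j = -\frac{1}{2\kappa_j} \int \e^{-\kappa_j t} V f_j \,\dd t.
\end{equation}

\begin{lemma} \label{lemma_block}
Let $k \geq 0$. For $\eta$ near $0$ there are real potentials $V_{k,\eta} \in C^{\infty}_0(\R)$, uniformly bounded and supported in a fixed interval, for which
$$
b_0 = \dots = b_{k-1} = 0, \qquad a_k = \eta b_k.
$$
\end{lemma}

\begin{proof}
Write $\kappa = \kappa_k$. The formulas \eqref{ab} define an analytic map $\Theta = (b_0, \ldots, b_{k-1}, a_k)$ on the real space $\mathcal{B} = L^1(\e^{(2\kappa-1)\abs{t}} \dd t)$. This space contains the reflectionless potential $V^0 = -2\kappa^2 \cosh^{-2}(\kappa t)$, whose Jost solutions are
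$$
f_j(t) = \e^{-\kappa_j t} \, \frac{\kappa_j + \kappa \tanh \kappa t}{\kappa_j + \kappa}.
$$
Substituting $V^0 f_j = f_j'' - \kappa_j^2 f_j$ in \eqref{ab}, we find $a_j = (\kappa_j - \kappa)/(\kappa_j + \kappa)$ for $j \leq k$ and $b_j = 0$ for $j < k$. Thus $\Theta(V^0) = 0$.

Let a dot denote the derivative in a direction $\varphi \in C^{\infty}_0(\R)$. To the left of $\supp \varphi$ one has $f_j \dot{f}_j' - f_j' \dot{f}_j = -\int \varphi f_j^2$. For $j < k$ this Wronskian equals $2\kappa_j (a_j \dot{b}_j - b_j \dot{a}_j)$, first for compactly supported $V$ and then on $\mathcal{B}$ by continuity. For $j = k$ and $V = V^0$ it equals $-2\kappa \dot{a}_k$, since $f_k \sim \e^{\kappa t}$ as $t \to -\infty$. So the components of $\dd\Theta(V^0)$ are nonzero multiples of the functionals $\varphi \mapsto \int \varphi f_j^2$, $0 \leq j \leq k$. These are linearly independent, because the $f_j$ decay at different rates as $t \to \infty$.

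Choose a subspace $Z \subset C^{\infty}_0(\R)$ of dimension $k+1$ on which $\dd\Theta(V^0)$ is invertible. Since $C^{\infty}_0$ is dense in $\mathcal{B}$, the implicit function theorem gives $V^1 \in C^{\infty}_0$ near $V^0$ with $\Theta(V^1) = 0$ and $\dd\Theta(V^1)|_Z$ invertible. At $V^1$ we have $b_k \neq 0$, as $f_k \neq 0$. Hence $(b_0, \ldots, b_{k-1}, a_k/b_k)$ is a system of coordinates on $V^1 + Z$ near $V^1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_example}]
Start with any real $V \in C^{\infty}_0((1,2))$ such that $V \neq 0$ and $\abs{V} \leq 1$. At each stage let $y_j$ be the solution of \eqref{ode} which equals $\e^{-\kappa_j t}$ for $t < 1$.

Suppose that $V$ has compact support and that, to the right of it, $y_j$ is a multiple of $\e^{-\kappa_j t}$ for all $j < k$. In that region $y_k = c_+ \e^{\kappa_k t} + c_- \e^{-\kappa_k t}$. If $c_+ = 0$ we do nothing. Otherwise we add the block $V_{k,\eta}(t - t_k)$, with $t_k$ large and $\eta = \e^{-2\kappa_k t_k} c_-/c_+$. By Lemma \ref{lemma_block}, all of $y_0, \ldots, y_k$ are then decaying exponentials to the right of the new support. For $j < k$ we have $\abs{y_j} + \abs{y_j'} \leq C_k \e^{-\kappa_j t}$ for $t \geq 0$, with $C_k$ independent of $t_k$. Since $\kappa_j \geq 1/2$, we can take $t_k$ so large that:
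\begin{itemize}
\item the block lies to the right of $k$ and of the previous support;
\item $\abs{V(t)} \leq t$ on the block;
\item $\abs{y_j} + \abs{y_j'} \leq \e^{-t/4}$ for $j < k$, from the left end of the block onwards.
\end{itemize}
Continuing in this way we obtain a smooth $V$ with $\abs{V(t)} \leq t$, for which $\abs{y_j} + \abs{y_j'} = O(\e^{-t/4})$ for every $j$.

For fixed $S$, the integral over the ball of $\abs{\nabla u}^2 + \abs{x}^{-2} \abs{u}^2 + \abs{q} \abs{u}^2$ is comparable to $\int_0^{\infty} ( \abs{y'}^2 + (1 + \abs{V}) \abs{y}^2 ) \,\dd t$. So each $y_j$ gives a function $u$ of finite energy. It is a solution across the origin as well, because $qu \in L^1$ and points have zero $H^1$ capacity. Near $\partial M$ it coincides with $\abs{x}^j S(x/\abs{x})$. Thus $C_{e,q}$ contains the Cauchy data of all harmonic polynomials, and these are dense in $C_{e,0}$.

Conversely, let $u$ be a solution of finite energy. By Hardy's inequality, each spherical harmonic component of $u$ gives a solution $y$ of \eqref{ode} with $y, y' \in L^2(0,\infty)$. The Wronskian of $y$ and $y_j$ is constant and integrable, so it vanishes, and $y$ is a multiple of $y_j$. Therefore $C_{e,q} \subset C_{e,0}$.
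\end{proof}

\appendix

\section{Wellposedness} \label{app_wellposed}

By Sobolev embedding, $\norm{uv}_{W^{1,n'}(M)} \lesssim \norm{u}_{H^1} \norm{v}_{H^1}$. Hence $B_{g,q}$ is bounded when $q \in W^{-1,n}(M)$. Write $\ip{q}{\varphi} = \int_M (f\varphi - \ip{F}{\dd\varphi}) \,\dd V$ with $f, F \in L^n(M)$, and split $f$ and $F$ into bounded parts and parts which are small in $L^n$. This gives
$$
\abs{\ip{q}{\abs{u}^2}} \leq \eta \norm{u}_{H^1}^2 + C_{\eta} \norm{u}_{L^2}^2
$$
for every $\eta > 0$, and \eqref{garding} follows.

Under \eqref{garding}, solutions form a closed subspace of $H^1(M)$ on which
$$
\norm{u}_{H^1} \lesssim \norm{u|_{\partial M}}_{H^{1/2}} + \norm{u}_{L^2}.
$$
By Rellich's theorem, $C_{g,q}$ is closed in $H^{1/2} \times H^{-1/2}$.

Finally, let $g = c\tilde{g}$ with $c$ smooth, and put $\rho = c^{(n-2)/4}$ and $A = \dd \log \rho$. Then $B_{g,q}(u/\rho, v/\rho) = B_{\tilde{g},\tilde{q}}(u,v)$, where
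$$
\ip{\tilde{q}}{\varphi} = \ip{q}{\rho^{-2} \varphi} + \int_M \big( \abs{A}_{\tilde{g}}^2 \, \varphi - \ip{A}{\dd\varphi}_{\tilde{g}} \big) \,\dd V_{\tilde{g}}.
$$
The last term does not depend on $q$. It is the sum of a bounded function and a smooth density on $\partial M$, so it lies in $W^{-1,n} \cap H^{-3/4}$. Passing from $(g,q)$ to $(\tilde{g},\tilde{q})$ thus preserves the hypotheses and the conclusion of Theorem \ref{thm_main}. We may consequently assume that $g = e \oplus g_0$. After multiplying the metric by a constant and rescaling $x_1$, we may also assume that $\abs{x_1} < 1$ on $M$.

\section{Boundary values} \label{app_boundary}

The following argument is adapted from \cite[Proposition 2.7]{CJLT2}.

\begin{lemma} \label{lemma_boundary}
Under the hypotheses of Theorem \ref{thm_conformal}, $c_1$ and $c_2$ have the same trace on $\partial M$.
\end{lemma}

\begin{proof}
Let $\gamma = c_j^{(n-2)/2}$, and let $U$ be real, nonconstant and harmonic for $g$ near $M$. Let $u$ minimize $\int_M \gamma \abs{\dd u}^2$ among functions with the same trace as $U$. The minimum $\mathcal{E}(U)$ is determined by the DN map. Since $\int_M \abs{\dd U}^2 = \int_M \ip{\dd U}{\dd u}$, the Cauchy--Schwarz inequality gives
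\begin{equation} \label{two_sided}
\Big( \int_M \abs{\dd U}^2 \Big)^2 \Big( \int_M \gamma^{-1} \abs{\dd U}^2 \Big)^{-1} \leq \mathcal{E}(U) \leq \int_M \gamma \abs{\dd U}^2.
\end{equation}
For almost every $x \in \partial M$, the mean of $\abs{\gamma - \gamma|_{\partial M}(x)}$ over $M \cap B(x,r)$ tends to $0$ with $r$; see \cite[Section 5.3]{EG}. For such $x$, let $U_r$ be the Green function of a slightly larger manifold, with pole at distance $r$ from $x$ on the exterior normal. Then $\int_M \abs{\dd U_r}^2$ is comparable to $r^{2-n}$, and the probability densities $\abs{\dd U_r}^2 / \int_M \abs{\dd U_r}^2$ are at most $C r^{n-2} (r + d(x,\,\cdot\,))^{2-2n}$. Since $2n-2 > n$, the means of $\gamma^{\pm 1}$ against these densities tend to $\gamma|_{\partial M}(x)^{\pm 1}$. By \eqref{two_sided}, $\mathcal{E}(U_r) / \int_M \abs{\dd U_r}^2$ tends to $\gamma|_{\partial M}(x)$.
\end{proof}

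\end{document}
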